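# Symplectic packings of Kähler surfaces of non-negative Kodaira dimension are unobstructed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,\omega)$ be a compact Kähler surface that is not rational or ruled. We prove that any finite disjoint union of balls, ellipsoids or other concave toric domains embeds symplectically into $(X,\omega)$ as soon as its volume is smaller than that of $X$. In particular the Gromov width is $\sqrt{[\omega]^2}$. We also prove the symplectic Nakai–Moishezon criterion asked for by Li and Usher. The proofs apply duality to the closed positive currents of a generic almost complex structure.

## 1. Introduction

Let $\Phi(z)=(\pi|z_1|^2,\pi|z_2|^2)$ on $(\mathbb C^2,\omega_0)$. A *concave toric domain* is a set $X_\Omega=\Phi^{-1}(\Omega)$, where $\Omega$ is the compact region under the graph of a continuous convex function $f:[0,l]\to[0,\infty)$ that vanishes exactly at $l$. Its volume is the area of $\Omega$. Triangles give the closed ellipsoids, including the ball $B(c)=\{\pi|z|^2\le c\}$.

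A *collection* $\mathcal X$ is a finite, possibly empty, disjoint union of concave toric domains. It *embeds* into $(X,\omega)$ if a neighbourhood of it embeds symplectically.

A closed connected 4-manifold is *rational or ruled* if it is diffeomorphic to $\mathbb{CP}^2$, to an $S^2$-bundle over a surface, or to a blow-up of one of these. For Kähler surfaces this is equivalent to Kodaira dimension $-\infty$ [FQ]. An *exceptional class* is the class of an embedded symplectic sphere of square $-1$. We identify $H_2$ with $H^2$.

### Previous results

The packing problem of Gromov and McDuff–Polterovich [MP] asks which unions of balls embed into a given symplectic manifold. For closed 4-manifolds the best results I know are the following.

* For $b^+=1$ the problem is solved by work of Biran [B1] and Li–Liu [LL]. They inflate along surfaces supplied by Seiberg–Witten theory. This supply is not available when $b^+>1$.
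* Volume is the only obstruction when all the balls are sufficiently small (Biran [B2], Buse–Hind–Opshtein [BHO]).
* Volume is the only obstruction on Kähler tori and K3 surfaces. This is due to Latschev–McDuff–Schlenk [LMS] and Entov–Verbitsky [EV1] for balls, and to Entov–Verbitsky [EV2] for ellipsoids. The method of [EV1, EV2] needs nearby complex structures that are not covered by curves. These do not exist in Kodaira dimension 1 or 2.
* In Kodaira dimension 1 or 2 with $b^+>1$, full packings by large balls were known for special Kähler classes. They come from maximal Seshadri constants, as in [St], or from an open dense subset shared with a ruled surface, as in [LMS].

### New results

**Theorem A.** *Let $(X,\omega)$ be a compact Kähler surface that is not rational or ruled. A collection $\mathcal X$ embeds into $(X,\omega)$ if and only if $\operatorname{Vol}\mathcal X<\operatorname{Vol}(X,\omega)=\frac12[\omega]^2$.*

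*The same holds for every closed connected symplectic 4-manifold, not rational or ruled, that has a compatible almost complex structure whose closed anti-invariant 2-forms span a space of dimension $b^+-1$.*

The Kähler form is arbitrary, and $X$ need not be minimal or projective. With the known rational and ruled cases, this solves the ball packing problem for all compact Kähler surfaces. For example:

* a product of closed surfaces of positive genus, with areas $A$ and $B$, has Gromov width $\sqrt{2AB}$;
* a smooth surface of degree $d\ge4$ in $\mathbb{CP}^3$, where lines have area 1, has Gromov width $\sqrt d$;
* every compact complex hyperbolic surface is fully packed by one ball.

For a Kähler surface, the *positive cone* is the component of $\{a\in H^{1,1}_{\mathbb R}:a^2>0\}$ containing the Kähler classes.

**Theorem B.** *Let $(X,\omega)$ be a compact Kähler surface that is not rational or ruled. Suppose that $a\in H^2(X;\mathbb R)$ is positive on all exceptional classes and that $a^{1,1}$ lies in the positive cone. Then $a$ contains a symplectic form deformation equivalent to $\omega$. The form can be chosen so that any given collection with $2\operatorname{Vol}\mathcal X<(a^{1,1})^2$ embeds.*

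The case $a=a^{1,1}$ answers Question 1.3 of Li–Usher [LU] affirmatively. The answer was known for $p_g=0$, which includes the rational and ruled surfaces, and [LU] treats certain configurations of negative curves.

A surface with canonical class $K$ has a *big diffeomorphism group* if its orientation-preserving diffeomorphisms fixing $K$ induce a finite-index subgroup of the orthogonal group of the lattice $K^\perp$.

**Theorem C.** *Let $X$ be a minimal surface of general type with $p_g\ge1$, $b^-\ge3$ and a big diffeomorphism group. Then almost every $a\in H^2(X;\mathbb R)$ with $a^2>0$ has the following property. Every collection with*
$$2\operatorname{Vol}\mathcal X<\min\{a^2,\ (K\cdot a)^2/K^2\}$$
*embeds for some symplectic form in the class $a$. In particular, the symplectic cone is dense in $\{a^2>0\}$.*

This applies to all complete intersections of general type [Be, Eb]. For the symplectic cones of elliptic surfaces see [H] and [DL]. I do not settle the packing problem for arbitrary symplectic forms with $b^+>1$.

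### Method and credit

Hamilton [H] reaches a large part of the positive cone of $E(n)$ from a single form. He perturbs the form to obtain surfaces whose intersections and self-intersections are all non-negative. He inflates along all of them, and then spreads the resulting classes by diffeomorphisms.

We work with all closed positive currents of a generically perturbed complex structure. Section 3 shows that these currents, like his surfaces, have non-negative intersections, apart from curves of negative square. Theorem 5.1, which resembles inflation, is proved with Sullivan's duality [Su] and gives Theorems A and B. Hamilton's diffeomorphism step then gives Theorem C.

Several other ideas are borrowed.

* Applying a Nakai–Moishezon criterion to a blow-up of a perturbed structure comes from [LMS, EV1], where the perturbation is integrable. The use of ergodicity for packings also comes from [EV1].
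* The gluing of toric potentials in Section 4 is in the spirit of Witt Nyström [WN].
* An almost complex Siu decomposition is stated in [TWZZ, Appendix B], with a different approach.
* I recall an angular energy bound and a density cut-off being used to split currents in a 2026 manuscript, attributed to OpenAI, on Donaldson's tamed-to-compatible question. I cannot give a precise reference, and I claim no priority for that device.

Section 3 does not rely on either of the last two works.

## 2. Quoted results

A *curve* is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. Its genus $g$ is the genus of the domain.

**(F1)** [MS, We] In an almost complex 4-manifold, a curve has finitely many singular points. Distinct curves meet in finitely many points and have non-negative intersection number. Also $C^2\ge c_1(C)+2g-2$, with equality exactly when $C$ is embedded. Given an open set $O$, there are arbitrarily $C^\infty$-small perturbations of $J$, unchanged outside $O$, for which every curve meeting $O$ satisfies $c_1(C)+g-1\ge0$.

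**(F2)** [Mc]; see also [We, Chapter 7]. If a closed connected symplectic 4-manifold contains a genus zero curve with $c_1\ge2$ for a tame $J$, then it is rational or ruled.

**(F3)** [P] Suppose that the density $\nu(x)=\lim_{r\to0}\mu(B_r(x))/\pi r^2$ of a Radon measure exists and is positive and finite $\mu$-almost everywhere. Then $\mu=\nu\,\mathcal H^2|_Z$ for a countably 2-rectifiable set $Z$.

**(F4)** [RT, DSS]; see [DW, §§4–5]. In a closed almost Hermitian 4-manifold, an integral 2-cycle whose oriented tangent planes are almost everywhere complex lines is a finite sum of curves with positive integer multiplicities.

**(F5)** [Sk] Let $D$ be an analytic subset of a complex manifold. If a closed positive current on the complement of $D$ has locally finite mass near $D$, then its extension by zero is closed.

**(F6)** [MQ] Let $Y$ be a closed oriented Riemannian 4-manifold. There is a closed Thom form $U=U_4+U_2+U_0$ on $TY$, supported in the closed unit disc bundle, with the following properties. For the Levi-Civita splitting, $U_k$ has vertical degree $k$ and horizontal degree $4-k$. Moreover $U_4=\varphi(|v|)\operatorname{vol}_{\rm vert}$, with $\varphi>0$ on $[0,1)$. (Pull back the Gaussian Mathai–Quillen form by $v\mapsto v/\sqrt{1-|v|^2}$.)

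## 3. Closed positive currents

Let $(Y,J)$ be a closed almost complex 4-manifold with a $J$-invariant metric, and put $F=\langle J\cdot,\cdot\rangle$. Let $G\to Y$ be the bundle of complex tangent lines, regarded as unit 2-vectors $e\wedge Je$.

A *positive current* is a functional on 2-forms of the form
$$T(\beta)=\int_G\beta(\xi)\,dm(\xi),$$
where $m=m_T$ is a finite positive measure on $G$. Its mass measure $\mu=\mu_T$ is the push-forward of $m$ to $Y$. The current is *closed* if it vanishes on exact forms. It then has a class $[T]\in H_2(Y;\mathbb R)$.

In this section $\xi,\eta\in G$ have base points $x,y$, and $\rho=d(x,y)$. For small $\rho$ we use the following notation:

* $\Pi$ is parallel transport from $y$ to $x$ along the short geodesic;
* $\theta=|\xi-\Pi\eta|$;
* $n$ is the length of the component orthogonal to $\eta$ of the unit radial vector $\partial_\rho\in T_yY$.

Constants $C$ depend only on the geometry, on fixed cut-off functions, and on the total masses.

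The first lemma is the usual monotonicity formula.

**Lemma 3.1.** *Let $T$ be closed and positive. Then $\mu(B_r(x))\le Cr^2$, and $\nu_T(x)=\lim_{r\to0}\mu(B_r(x))/\pi r^2$ exists for every $x$. The functions*
$$N_r(x)=\int_{\rho<r}\frac{n^2}{\rho^2}\,dm(\eta)$$
*are uniformly bounded for small $r$ and tend to $0$ pointwise as $r\to0$.*

*Proof.* Fix $x$ and put $\beta=\iota_{\rho\partial_\rho}F$. Then $d\beta=2F+O(\rho)$, and $(d\rho\wedge\beta)(\eta)=\rho(1-n^2)$.

Let $\chi\geq 0$ be smooth and non-increasing, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Put $I(r)=r^{-2}\int\chi(\rho/r)\,d\mu$. For $r$ below a fixed radius $r_0$, the identity $T\big(d(\chi(\rho/r)\beta)\big)=0$ gives
$$I'(r)\ge r^{-4}\int\rho\,|\chi'(\rho/r)|\,n^2\,dm-C\,I(r),$$
with $C$ independent of $\chi$ and $x$. So $e^{Cr}I(r)$ is non-decreasing. Letting $\chi$ increase to $1_{[0,1)}$ proves the first two claims.

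Now fix $\chi$ and integrate the inequality over $(0,r_0)$. For $0<\rho<r_0/2$ we have
$$\int_0^{r_0}r^{-4}\rho\,|\chi'(\rho/r)|\,dr=\rho^{-2}\int_0^1s^2|\chi'(s)|\,ds.$$
Hence $N_{r_0/2}(x)\le C$. Since $\mu(\{x\})=0$, dominated convergence gives $N_r(x)\to0$. ∎

**Lemma 3.2.** *There is $c>0$ such that, for closed positive currents $T,S$ and small $\varepsilon$,*
$$[T]\cdot[S]\ \ge\ c\,\varepsilon^{-4}\iint_{\rho<\varepsilon/2}\theta^2\,dm_T\,dm_S\ -\ C\varepsilon^{-2}(\mu_T\times\mu_S)\{\rho<\varepsilon\}.$$

*Proof.* Near the diagonal of $Y\times Y$ define $\Xi(x,y)=\exp_x^{-1}y\in TY$. Let $\Theta_\varepsilon$ be the pull-back of the form $U$ of (F6) by $\Xi/\varepsilon$, extended by zero. It is Poincaré dual to the diagonal, so
$$[T]\cdot[S]=\iint\Theta_\varepsilon(\xi\times\eta)\,dm_T(\xi)\,dm_S(\eta).$$

The horizontal part of $d\Xi(u,w)$ is $u$. By the Jacobi equation, its vertical part is $\Pi w-u+O(\rho^2)(|u|+|w|)$. The terms $U_2$ and $U_0$ contribute $O(\varepsilon^{-2})$. Thus, for $\rho<\varepsilon$,
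$$\Theta_\varepsilon(\xi\times\eta)=\varepsilon^{-4}\varphi(\rho/\varepsilon)\operatorname{vol}(\xi\wedge\Pi\eta)+O(\varepsilon^{-2}).$$

The self-dual and anti-self-dual parts of a unit simple 2-vector both have squared length $\frac12$. So for $\zeta=\Pi\eta$,
$$\operatorname{vol}(\xi\wedge\zeta)=\langle\xi^+,\zeta^+\rangle-\langle\xi^-,\zeta^-\rangle=\tfrac12|\xi-\zeta|^2-|\xi^+-\zeta^+|^2.$$
The self-dual part of every complex line is the metric dual of $F/2$. Hence $|\xi^+-\zeta^+|\le C\rho$, and $\operatorname{vol}(\xi\wedge\Pi\eta)\ge\frac12\theta^2-C\rho^2$. Substituting proves the lemma. ∎

Combining Lemmas 3.1 and 3.2 gives two consequences. Dropping the first term and using dominated convergence, we get
$$[T]\cdot[S]\ge-C\int\nu_S\,d\mu_T.\tag{1}$$
Taking $S=T$ and replacing $\varepsilon$ by $2\varepsilon$, we get
$$E_\varepsilon:=\varepsilon^{-4}\iint_{\rho<\varepsilon}\theta^2\,dm\,dm\le C.\tag{2}$$

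**Lemma 3.3.** *Let $T$ be closed and positive, with density $\nu$. Then $h(\nu)T$ is closed for every $h\in C^1(\mathbb R)$, and hence for every bounded pointwise limit of such functions.*

*Proof.* Choose a smooth function $\psi$ on $[0,\infty)$, supported in $[0,1)$, with $\pi\int_0^1\psi=1$. Put
$$f_\varepsilon(x)=\varepsilon^{-2}\int\psi(\rho^2/\varepsilon^2)\,d\mu(y).$$
These functions are smooth. By Lemma 3.1 they are uniformly bounded and converge pointwise to $\nu$. We claim that
$$\int_G\big|df_\varepsilon|_\xi\big|\,dm(\xi)\longrightarrow0.\tag{3}$$

Fix $\xi$ and a unit vector $e_1$ in it. Take real normal coordinates $t=(t_1,\dots,t_4)$ at $x$ with $\partial_1=e_1$ and $\partial_2=Je_1$. Write $\eta^{jk}=(dt_j\wedge dt_k)(\eta)$. Differentiating the squared distance gives
$$df_\varepsilon(e_1)=-2\varepsilon^{-4}\int\psi'(\rho^2/\varepsilon^2)\,t_1\,dm(\eta).$$
Applying $T$ to $d\big(\psi(|t|^2/\varepsilon^2)\,dt_2\big)$ gives
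$$0=\int\psi'(\rho^2/\varepsilon^2)\,\big(t_1\eta^{12}+t_3\eta^{32}+t_4\eta^{42}\big)\,dm(\eta).$$

The coordinate frame differs from the radially parallel frame by $O(\rho^2)$. Therefore
$$\eta^{12}=1-\tfrac12\theta^2+O(\rho^2),\qquad |\eta^{32}|+|\eta^{42}|\le C(\theta+\rho^2).$$
The map $\Pi$ sends $\rho\partial_\rho$ to the vector $t$, and the orthogonal projections onto $\xi$ and $\Pi\eta$ differ by at most $C\theta$. Hence $|t_3|+|t_4|\le C\rho(n+\theta)$. Combining the two integral identities now yields
$$\big|df_\varepsilon|_\xi\big|\le C\varepsilon^{-4}\int_{\rho<\varepsilon}\big(\rho\theta^2+\rho n\theta+\rho^3\big)\,dm(\eta).$$

Integrate over $\xi$. For the middle term use Cauchy–Schwarz and $\varepsilon^{-4}\rho^2\le\rho^{-2}$. The integral in (3) is then at most
$$C\Big(\varepsilon E_\varepsilon+E_\varepsilon^{1/2}\Big(\int N_\varepsilon\,d\mu\Big)^{1/2}+\varepsilon\Big).$$
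This tends to $0$ by (2) and Lemma 3.1, which proves (3).

For any 1-form $\alpha$, closedness of $T$ gives
$$0=T\big(h(f_\varepsilon)\,d\alpha\big)+T\big(h'(f_\varepsilon)\,df_\varepsilon\wedge\alpha\big).$$
The second term tends to $0$ by (3), and the first tends to $(h(\nu)T)(d\alpha)$. ∎

**Proposition 3.4.** *Every closed positive current can be written as*
$$T=P+\sum_jc_jC_j.$$
*Here $P$ is closed and positive with $[P]^2\ge0$, the $C_j$ are curves of negative square, and $c_j>0$. The sum is at most countable and converges in mass.*

*Proof.* For $k\in\mathbb Z$ let $Z_k=\{2^k\le\nu<2^{k+1}\}$. By Lemma 3.3 the positive currents
$$R=1_{\{\nu=0\}}T,\qquad 1_{Z_k}T,\qquad T_k=\nu^{-1}1_{Z_k}T$$
are closed.

We first show that $T_k$ is an integral cycle. By the differentiation theorem for Radon measures, $\mu|_{Z_k}$ has density $\nu$ almost everywhere on $Z_k$. By (F3), $T_k=\bar\xi\,\mathcal H^2|_Z$ for a rectifiable set $Z$ of finite measure. Here $\bar\xi(x)$ is an average of complex lines, so it is $J$-invariant and $F(\bar\xi)=1$.

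At almost every $x\in Z$, the rescalings of $T_k$ converge to the closed current $\bar\xi(x)\,\mathcal H^2|_V$, where $V$ is the approximate tangent plane. Test this current on $d(\ell\alpha)$, where $\ell$ is a linear function vanishing on $V$ and $\alpha$ is any compactly supported 1-form. This gives $\iota_{d\ell}\bar\xi(x)=0$, so $\bar\xi(x)\in\Lambda^2V$. Hence $V$ is a complex line and $\bar\xi(x)$ is its positive unit 2-vector. Thus $T_k$ is an integral cycle of multiplicity one.

By (F4), $T_k$ is a finite sum of curves. The current $\nu T_k=1_{Z_k}T$ is closed too. Each of these curves remains connected after the finitely many singular and intersection points are removed, so $\nu$ is almost everywhere constant on it. Summing over $k$ gives
$$T=R+\sum_ic_iC_i,\qquad c_i>0,$$
with convergence in mass.

We have $\nu_R\le\nu$ and $c_i\nu_{C_i}\le\nu$, while $\nu=0$ holds $\mu_R$-almost everywhere. So (1) gives $[R]^2\ge0$ and $[R]\cdot C_i\ge0$. Let $P$ be the sum of $R$ and the terms with $C_i^2\ge0$. By (F1), all intersection numbers among its summands are non-negative. Hence $[P]^2\ge0$. ∎

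We also need a relative form of Sullivan's duality.

**Lemma 3.5.** *Let $D\subset Y$ be a finite, possibly empty, union of curves near which $J$ is integrable. Let $\sigma$ be a closed 2-form that tames $J$ at every point of $D$. Suppose that $T(\sigma)>0$ for every non-zero closed positive current with $\mu_T(D)=0$. Then $\sigma+d\alpha$ tames $J$ for some 1-form $\alpha$ vanishing near $D$.*

*Proof.* Suppose not. Then the functions $\xi\mapsto(\sigma+d\alpha)(\xi)$ form an affine subspace of $C(G)$ that misses the open convex cone of positive functions. By Hahn–Banach and Riesz, there is a non-zero positive current $T$ with $T(\sigma)\le0$ and $T(d\alpha)=0$ for all $\alpha$ vanishing near $D$.

Put $T'=1_{Y\setminus D}T$. Since $\sigma$ is positive on complex lines over $D$, we have $T'\ne0$ and $T'(\sigma)\le0$. The current $T'$ has finite mass and is closed on $Y\setminus D$. By (F5) it is closed on $Y$, which contradicts the hypothesis. ∎

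## 4. A local model for concave toric domains

Write $dd^c=\frac i2\partial\bar\partial$, so that $\omega_0=dd^c|z|^2$.

Given a concave toric domain $X_\Omega$, choose a closed convex unbounded polygon $\Delta\subset\mathbb R_{\ge0}^2\setminus\Omega$ with the following properties:

* its vertices are rational, and its two unbounded edges lie on the two axes;
* at each vertex the primitive edge vectors form a basis of $\mathbb Z^2$;
* the area $v_\Delta$ of $\mathbb R^2_{\ge0}\setminus\Delta$ is as close to $\operatorname{area}\Omega$ as we wish.

To obtain $\Delta$, approximate the convex set $\mathbb R^2_{\ge0}\setminus\Omega$ from inside by a rational polygon, and resolve its corners by small cuts.

Choose $k\in\mathbb N$ such that $k\Delta$ has integer vertices. Let $A$ be the set of lattice points on the bounded edges of $k\Delta$, and put
$$u_\Delta=\frac1{k\pi}\log\sum_{q\in A}|z^q|^2 .$$
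This function is smooth and plurisubharmonic on $\mathbb C^2\setminus0$, and tends to $-\infty$ at $0$.

Let $W\subset\mathbb C^2\times\mathbb{CP}^{|A|-1}$ be the closure of the graph of $z\mapsto[z^q]_{q\in A}$. It is the smooth toric surface of $\Delta$. Indeed, the chart at a vertex $q_0$ has coordinate ring generated by $z_1,z_2$ and the $z^{q-q_0}$. Their exponents lie in the cone at $q_0$ and include both primitive edge vectors.

The projection $W\to\mathbb C^2$ is an iterated blow-up over the origin. The form $dd^c(|z|^2+u_\Delta)$ extends to a Kähler form on $W$, namely the restriction of $\omega_0+k^{-1}\omega_{FS}$.

The area of each exceptional component is the lattice length of the corresponding edge of $\Delta$. The $j$-th blow-up removes from the quadrant a standard triangle, of some size $w_j$ and area $w_j^2/2$. Let $E_j$ be the total transform of its exceptional curve, so that $E_i\cdot E_j=-\delta_{ij}$. The areas of the exceptional components are then given by pairing with the class
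$$e_\Delta=-\sum_jw_jE_j,\qquad\text{and}\qquad e_\Delta^2=-\sum_jw_j^2=-2v_\Delta.\tag{4}$$

**Lemma 4.1.** *For every $r>0$ there is a smooth strictly plurisubharmonic function $\hat u$ on $\{|z|<r\}$, equal to $|z|^2+u_\Delta$ for $|z|\ge r/2$, such that $X_\Omega$ embeds into $(\{|z|<r\},dd^c\hat u)$.*

*Proof.* Let $\hat u$ be a regularized maximum of $|z|^2+u_\Delta$ and $|z|^2-M$, with $M$ large. It is strictly plurisubharmonic. It equals the first function for $|z|\ge r/2$ and the second near $0$. It has the form $H(s_1,s_2)$, where $s_j=|z_j|^2$ and $H$ is smooth.

Write $H_j=\partial H/\partial s_j$. Since $\partial(s_jH_j)/\partial s_j=\hat u_{z_j\bar z_j}>0$, we have $H_j>0$. The smooth map
$$\Psi(z)=\big(\sqrt{H_1}\,z_1,\ \sqrt{H_2}\,z_2\big)$$
satisfies
$$\Psi^*\omega_0=\tfrac12\sum_j d(s_jH_j)\wedge d\arg z_j=dd^c\hat u.$$
In particular it is a local diffeomorphism.

On $\{z_1z_2\ne0\}$ the map $\Psi$ is injective. Indeed, it preserves arguments, and $(s_1H_1,s_2H_2)$ is the gradient of a strictly convex function of $(\log s_1,\log s_2)$ on a convex domain. A local diffeomorphism that is injective on a dense open set is injective. So $\Psi$ is an open embedding.

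For $|z|\ge r/2$,
$$\Phi(\Psi(z))=\Phi(z)+\frac{\sum_{q\in A}|z^q|^2\,q/k}{\sum_{q\in A}|z^q|^2}\in\Delta .$$
Thus $X_\Omega$ misses $\Psi(\{|z|=r/2\})$. Since $X_\Omega$ is connected and contains $0=\Psi(0)$, it lies in $\Psi(\{|z|<r/2\})$. The map $\Psi^{-1}$ is the required embedding. ∎

## 5. The inflation theorem

**Theorem 5.1.** *Let $(X,\omega)$ be a closed connected symplectic 4-manifold that is not rational or ruled, and let $J_0$ be $\omega$-tame. Let $a\in H^2(X;\mathbb R)$, and let $\mathcal X$ be a collection of volume $v\ge0$. Assume that:*

1. *$a\cdot E>0$ for every exceptional class $E$;*
2. *$a\cdot[T]>\sqrt{2v\,[T]^2}$ for every non-zero closed positive $J_0$-current $T$ with $[T]^2\ge0$.*

*Then $a$ contains a symplectic form $\omega'$ such that $\mathcal X$ embeds into $(X,\omega')$, and $\omega$ and $\omega'$ tame a common almost complex structure.*

*Proof.* **Step 1: condition 2 is open.** We claim that there are $v'>v$ and a $C^0$-open neighbourhood $\mathcal U$ of $J_0$, consisting of $\omega$-tame structures, such that
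$$a\cdot[T]>\sqrt{2v'[T]^2}\tag{5}$$
for all $J\in\mathcal U$ and all non-zero closed positive $J$-currents with $[T]^2\ge0$.

Otherwise there are $J_l\to J_0$, $v_l\downarrow v$ and currents $T_l$ violating (5). Normalize them by $T_l(\omega)=1$. Regard them as measures on the compact bundle of oriented 2-planes, for a fixed metric. Their masses are bounded, because $\omega$ tames the $J_l$ uniformly.

A weak limit of a subsequence is supported on $J_0$-complex lines. It defines a closed positive $J_0$-current $T$ with $T(\omega)=1$. The homology classes converge, so $[T]^2\ge0$ and $a\cdot[T]\le\sqrt{2v[T]^2}$. This contradicts condition 2.

**Step 2: blow up and perturb.** For each component $X_{\Omega_i}$ of $\mathcal X$, choose $\Delta_i$ as in Section 4, with $\sum_i v_{\Delta_i}<v'$. Choose distinct points $x_i\in X$, and charts centred at them in which $J_0(x_i)$ is standard. A $C^0$-small change of $J_0$ gives $J\in\mathcal U$ that is standard on small disjoint closed coordinate balls $V_i$ about the $x_i$.

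Let $p:Y\to X$ be obtained by performing at each $x_i$ the iterated blow-up given by $\Delta_i$. Let $D$ be the exceptional set, with components $D_j$. The structure $J$ lifts to $Y$, and $p$ is pseudoholomorphic.

A curve in $Y$ that is not contained in $D$ meets $O=Y\setminus p^{-1}(\bigcup V_i)$, since $\mathbb C^2$ contains no compact curves. Perturb $J$ on $O$ as in (F1), staying in $\mathcal U$. Every curve $C\not\subset D$ then satisfies
$$C^2\ge c_1(C)+2g-2\ge g-1.$$
So if $C^2<0$, then $C$ is an embedded sphere with $C^2=-1$ and $c_1(C)=1$.

Such a sphere is disjoint from $D$. Indeed, $K_Y=p^*K_X+\sum_j k_jD_j$ with all $k_j\ge1$. If $C$ met $D$, then $p(C)$ would be a genus zero curve in $X$ with
$$c_1(p(C))=1+\sum_j k_j\,D_j\cdot C\ge2,$$
contrary to (F2). We conclude:

$(\ast)$ *Every curve of negative square in $Y$ that is not contained in $D$ is disjoint from $D$, and its projection represents an exceptional class of $(X,\omega)$.*

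**Step 3: a closed form on $Y$.** By the Poincaré lemma, choose a closed form $\sigma_0$ in the class $a$ that equals $\omega_0$ near each $x_i$. Let $\chi_i$ be a cut-off function supported in the interior of $V_i$ and equal to $1$ near $x_i$. The form
$$\sigma=\sigma_0+\sum_idd^c(\chi_iu_{\Delta_i})$$
on $Y\setminus D$ extends to a smooth closed form on $Y$ that is Kähler near $D$.

There is an orthogonal splitting $H^2(Y;\mathbb R)=p^*H^2(X;\mathbb R)\oplus N$, where $N$ is spanned by the $D_j$ and is negative definite. The form $\sigma-p^*\sigma_0$ is exact off $D$, so its class $e$ lies in $N$. This class is determined by the areas of the $D_j$. By (4),
$$[\sigma]=p^*a+e,\qquad -e^2=2\sum_iv_{\Delta_i}<2v'.$$

**Step 4: positivity on currents.** Let $T\ne0$ be a closed positive current on $Y$ with $\mu_T(D)=0$. Write $T=P+\sum c_jC_j$ as in Proposition 3.4. No $C_j$ lies in $D$. By $(\ast)$ and condition 1, $\int_{C_j}\sigma=a\cdot p_*C_j>0$.

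Suppose that $P\ne0$. Since $P$ has no mass on $D$, its push-forward $p_*P$ is a non-zero closed positive $J$-current on $X$. Let $B$ be its class, and write $[P]=p^*B+b$ with $b\in N$. From $[P]^2\ge0$ we get $B^2\ge-b^2\ge0$. Cauchy–Schwarz in $N$ and (5) give
$$P(\sigma)=a\cdot B+e\cdot b\ \ge\ a\cdot B-\sqrt{(-e^2)(-b^2)}\ \ge\ a\cdot B-\sqrt{2v'B^2}\ >\ 0.$$
So $T(\sigma)>0$ in every case. By Lemma 3.5, there is a 1-form $\alpha$ vanishing near $D$ such that $\sigma+d\alpha$ tames $J$ on $Y$.

**Step 5: return to $X$.** Regard $\sigma+d\alpha$ as a form on the complement of the points $x_i$. On a small punctured ball about $x_i$ it equals $dd^c(|z|^2+u_{\Delta_i})$. Replace it there by the form $dd^c\hat u_i$ of Lemma 4.1.

The result is a smooth closed form $\omega'$ on $X$ that tames $J$. The domains $X_{\Omega_i}$ embed into these disjoint balls. Finally,
$$\omega'=\sigma_0+d\alpha+\sum_idd^c\phi_i,$$
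where $\phi_i$ equals $\hat u_i-|z|^2$ on the small ball and $\chi_iu_{\Delta_i}$ outside it. Each $\phi_i$ is smooth and supported in $V_i$, so $[\omega']=a$. ∎

## 6. Proofs of the main theorems

We use the reverse Cauchy–Schwarz inequality in a space of signature $(1,q)$. If $a^2>0$, and $B\neq0$ lies in the closure of the component of $\{x^2>0\}$ containing $a$, then
$$a\cdot B>0\qquad\text{and}\qquad a\cdot B\ge\sqrt{a^2B^2}.\tag{6}$$

### Proof of Theorem A

The volume condition is necessary, because a neighbourhood of $\mathcal X$ must embed.

For the converse, let $J_0$ be compatible with $\omega$, and suppose that its space $\mathcal H$ of closed anti-invariant 2-forms has dimension $b^+-1$. This holds for a Kähler surface: $\mathcal H$ consists of the real parts of holomorphic 2-forms, and $2p_g=b^+-1$.

The forms in $\mathcal H$ are self-dual and pointwise orthogonal to $\omega$. So $\mathcal H$ injects into $H^2(X;\mathbb R)$ as a positive definite subspace. Its orthogonal complement $L$ has signature $(1,b^-)$ and contains $[\omega]$.

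Anti-invariant forms vanish on complex lines. Hence every non-zero closed positive $J_0$-current $T$ has $[T]\in L$. It also has $[\omega]\cdot[T]>0$.

Suppose that $2\operatorname{Vol}\mathcal X<[\omega]^2$. Then (6) gives condition 2 of Theorem 5.1 for $a=[\omega]$, and condition 1 is automatic. We obtain a form $\omega'$, cohomologous to $\omega$, such that $\mathcal X$ embeds into $(X,\omega')$.

Both forms tame the same almost complex structure. So the segment between them consists of cohomologous symplectic forms. By Moser's theorem, $(X,\omega')$ is symplectomorphic to $(X,\omega)$. ∎

**A non-Kähler example.** The Kodaira–Thurston manifold has $b^+=2$ and a coframe with $de^1=de^2=de^4=0$ and $de^3=e^1\wedge e^2$. Declare this coframe orthonormal and take $\omega=e^1\wedge e^4+e^2\wedge e^3$. The form $e^1\wedge e^3+e^4\wedge e^2$ is closed and anti-invariant, so Theorem A applies.

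### Proof of Theorem B

Take $J_0$ to be the complex structure, so that $L=H^{1,1}_{\mathbb R}$. Let $T\ne0$ be closed and positive with $[T]^2\ge0$. Then $[T]$ is a non-zero class in the closure of the positive cone, and $a\cdot[T]=a^{1,1}\cdot[T]$.

By (6), condition 2 of Theorem 5.1 holds whenever $2\operatorname{Vol}\mathcal X<(a^{1,1})^2$. Condition 1 is assumed. The resulting form is joined to $\omega$ by a segment of symplectic forms. ∎

### Proof of Theorem C

The class $K$ is nef and lies in the positive cone. There are no exceptional classes. Indeed, by Gromov compactness such a class $E$ would be represented by an effective divisor, while $K\cdot E=-1$.

The space $V=K^\perp\subset H^2(X;\mathbb R)$ has signature $(2p_g,b^-)$. Its identity isometry group $\mathsf G=SO_0(2p_g,b^-)$ is a simple Lie group with finite centre. By the hypothesis and the Borel–Harish-Chandra theorem, the elements of $\mathsf G$ induced by diffeomorphisms fixing $K$ form a lattice $\Gamma$.

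For $c\neq0$, the group $\mathsf G$ acts transitively on $Q_c=\{w\in V:w^2=c\}$, with non-compact stabilizers. Moore's theorem [Mo] states that a lattice in such a group acts ergodically on the quotient by any closed non-compact subgroup. So $\Gamma$ acts ergodically on $Q_c$.

Fix a collection $\mathcal X$ of volume $v$. Let $U_{\mathcal X}\subset V$ be the set of $w$ such that $\mathcal X$ embeds for some symplectic form in the class $K+w$. This set is $\Gamma$-invariant. It is also open: the domains are star-shaped, so a basis of $H^2(X;\mathbb R)$ can be represented by closed forms vanishing near the embedded collection, and we may add small multiples of these forms.

Let $c\ne0$ satisfy $2v<\min\{K^2+c,K^2\}$. Then $U_{\mathcal X}$ meets $Q_c$, by Theorem B:

* if $c<0$, take $w\in Q_c\cap H^{1,1}_{\mathbb R}$;
* if $c>0$, take $w\in Q_c\cap(H^{2,0}\oplus H^{0,2})_{\mathbb R}$.

By ergodicity, $U_{\mathcal X}$ has full measure in $Q_c$. By Fubini, it contains almost every $w$ with $2v<\min\{(K+w)^2,K^2\}$.

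Apply this to the countably many collections defined by polygons with rational vertices. Every collection is contained in one of these with arbitrarily little extra volume. This proves the theorem for almost every class of positive square of the form $K+w$.

The property is preserved under positive rescaling of $a$. It is also preserved under $a\mapsto-a$, because complex conjugation is an anti-symplectic map preserving every toric domain. Since $\{K\cdot a=0\}$ has measure zero, the theorem follows. ∎
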